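# Long time wave kinetic theory of the inviscid Zakharov–Kuznetsov equation with $d\ge 3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the three-wave kinetic equation from the Zakharov–Kuznetsov equation in dimension $d\ge3$, without viscosity, noise or frequency cutoff. The data are Gaussian on a torus of size $L$, and the nonlinearity has strength $L^{-\beta}$ with $0<\beta<1/2$. With high probability the solution stays smooth, and its spectrum follows the kinetic equation, on every compact subinterval of the lifespan of the kinetic solution. No smallness of the spectrum or of the kinetic time is required. We also prove propagation of chaos on the same interval.

**Contents.** 1. Introduction. 2. The perturbation expansion. 3. Lattice point counting and convergence results. A. Counting and dispersive estimates. B. The kinetic equation.

## 1. Introduction

We study the statistics of weakly nonlinear solutions of the Zakharov–Kuznetsov equation [ZK]
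$$\partial_t\psi+\Delta\partial_{x_1}\psi=\alpha\,\partial_{x_1}(\psi^2).\tag{ZK}$$

### 1.1. Wave turbulence theory

Write $k=(k_x,k_\perp)$ and put
$$\Lambda(k)=k_x|k|^2,\qquad \Omega_k(p)=\Lambda(p)+\Lambda(k-p)-\Lambda(k).$$
Wave turbulence theory [ZLF, Na] predicts that the spectrum of a random solution evolves, in the time $\tau=t/T_{\rm kin}$, by
$$\partial_\tau n=\mathcal G(n,n)-2\gamma_0[n]\,n,\tag{WKE}$$
where
$$\mathcal G(f,g)(k)=k_x^2\!\int\! f(p)g(k-p)\delta(\Omega_k(p))\,dp,\qquad \gamma_0[f](k)=k_x\!\int\!(k_x-p_x)f(p)\delta(\Omega_k(p))\,dp .$$
Both are set to zero when $k_x=0$.

Ma [Ma] added a viscosity to (ZK) and justified the first Taylor coefficient of (WKE), for $t\le L^{-\varepsilon}T_{\rm kin}$. On that interval the spectrum changes by $o(1)$. The phenomena that motivate the theory, such as cascades and relaxation, occur when the spectrum has moved far from its initial value. So the basic question is whether (WKE) describes the conservative equation for as long as (WKE) has a solution. We show that it does.

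### 1.2. The setup of this paper

We work on $\mathbb R^d/(2\pi L\mathbb Z)^d$ and write
$$\psi=L^{-d/2}\sum_{k\in\mathbb Z^d_L}\psi_ke^{ik\cdot x},\qquad \mathbb Z_L^d=L^{-1}\mathbb Z^d,\qquad \psi_k(0)=\sqrt{n_{\rm in}(k)}\,\eta_k .$$
The $\eta_k$ are standard complex Gaussians, independent except for the relation $\eta_{-k}=\overline{\eta_k}$. In this normalization $T_{\rm kin}=(4\pi\alpha^2)^{-1}$.

We assume that $n_{\rm in}\in C_0^\infty(\mathbb R^d)$ is even, nonnegative, supported in $|k|\le D$ for some $D\ge1$, and zero on $\{k_x=0\}$. The last condition says that the averages of $\psi$ along lines in the $x_1$ direction, which are conserved, vanish.

By Appendix B, (WKE) has a unique maximal solution $n\ge0$ in the norm $\sup_k\langle k\rangle^{d+2}|n|$. We denote its lifespan by $\tau_{\max}\in(0,\infty]$.

### 1.3. Statement of the results

**Theorem 1.1.** *Let $d\ge3$, $0<\beta<1/2$ and $\alpha=L^{-\beta}$. Fix $\tau_*<\tau_{\max}$ and $A\ge1$, and put $T_{\max}=\tau_*T_{\rm kin}$. There is $c>0$ such that, for large $L$, the following hold with an event $\mathcal E$ of probability at least $1-L^{-A}$.*

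1. *On $\mathcal E$, (ZK) has a unique smooth solution on $[0,T_{\max}]$.*
2. *The spectrum follows (WKE):*
$$\sup_{0\le t\le T_{\max}}\ \sup_{k\in\mathbb Z_L^d}\Big|\mathbb E\big(1_{\mathcal E}|\psi_k(t)|^2\big)-n(t/T_{\rm kin},k)\Big|\le L^{-c}.$$
3. *For each fixed $m$, uniformly in $t\le T_{\max}$ and $k_1,\dots,k_m$,*
$$\mathbb E\Big(1_{\mathcal E}\prod_{i=1}^m\psi_{k_i}(t)\Big)=\sum_{\text{pairings}}\ \prod_{\{i,j\}}1_{k_i+k_j=0}\;n(t/T_{\rm kin},k_i)+O_m(L^{-c}).$$

**Remark 1.2.** Part (1) is a substantial part of the result. The equation loses a derivative, and the classical energy estimate is effective only up to times of about $\alpha^{-1}=o(T_{\rm kin})$.

**Remark 1.3.** By the case $m=4$, the empirical spectrum $L^{-d}\sum_k\varphi(k)|\psi_k(\tau T_{\rm kin})|^2$ converges in probability to $\int\varphi\,n(\tau)\,dk$, for every $\varphi\in C_0^\infty$ and $\tau<\tau_{\max}$.

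**Remark 1.4.** The range of $\beta$ is that of [Ma] without the endpoint $1/2$, where $T_{\rm kin}\sim L$. Also, [Ma] does not assume $n_{\rm in}=0$ on $\{k_x=0\}$. We do not remove these two restrictions, and we do not treat $d=2$.

### 1.4. Ideas of the proof

**1.4.1. The approximate solution.** The Picard series cannot be expected to converge at large kinetic times. We put the damping predicted by (WKE) into the linear flow and restore it through a counterterm, which depends on a complex parameter $z$. With a suitable counterterm, the leading part of the expansion in $z$ has positive terms, as in Wild's sum for the Boltzmann equation [Wi]. Positivity makes it converge beyond $z=1$ on the whole lifespan. One expansion therefore covers all of $[0,T_{\max}]$.

**1.4.2. The Dyson equation.** We resum the two-point insertions in the Feynman diagrams, following Wyld, Kraichnan and Martin–Siggia–Rose [Wy, Kr, MSR]. We solve the truncated Dyson equation near the kinetic solution for complex $z$. Cauchy's estimate then bounds the terms of the expansion up to an order that is a small power of $L$.

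**1.4.3. Lattice point counting.** The remaining diagrams must gain a power of $L$ proportional to their size. We bound the gain below by the rank of a family of linear forms. We then show that this rank is proportional to the size unless the diagram contains long ladders.

**1.4.4. Ladders.** Long ladders are summed by an $\ell^2$ estimate that uses dispersion and causality. After this summation they are dominated by ladders with two rungs.

**1.4.5. The loss of derivative.** Fast waves cross the random background quickly, which compensates the derivative in the nonlinearity. The loss that remains is caused by the lattice. It costs a radius of analyticity of about $\sqrt{T_{\rm kin}/L}$, which our approximate solution can afford.

### 1.5. Notations

Put $T=\alpha^{-2}$, $I=[0,T_{\max}]$ and $\delta_T(x)=T\langle Tx\rangle^{-1}$. Thus $L=T^{1/(2\beta)}\gg T$. We write $\sum^*$ for a lattice sum with a factor $L^{-d}$ for each free vector, and $\ell^p$ is normalized in the same way.

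The order of the expansion is $N=\lfloor T^\kappa\rfloor$. When $m$-th moments are considered, $K=10m(D+1)N$. Constants $c,C>0$ may depend on $d,\beta,n_{\rm in},\tau_*,A,m$, but never on $\kappa$, which is chosen small after them. Thus $K^C$ absorbs logarithms, and we may write $T^{-c}$ for $K^CT^{-c}$. The Hölder exponent $\theta$ is small and fixed. The function $\varphi$ is a smooth even cutoff, equal to $1$ on the unit ball and supported in its double.

### 1.6. A short survey of previous papers

(1) *The cubic Schrödinger equation.* After [LS, BGHS, CG, DH1], Deng and Hani reached the kinetic time [DH2, DH3] and then the full kinetic lifespan [DH4]. The last paper is the model for our statement. It concerns a semilinear four-wave problem and uses a layered cumulant expansion.

(2) *Quadratic equations.* For ZK, Staffilani and Tran [ST] and Hannani, Rosenzweig, Staffilani and Tran [HRST] reach the kinetic time on a lattice with added noise. The paper [Ma] treats the viscous PDE below the kinetic time. Other quadratic models are studied in [ACG, Br, dSST].

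(3) *Equations that lose derivatives.* The results for water waves [DIP] and for the quasilinear MMT model [Lü] stop before the kinetic time. To our knowledge, Theorem 1.1 is the first derivation on the full kinetic lifespan for a three-wave PDE, and the first for a PDE with a loss of derivative.

(4) *Borrowed ideas.* Combining an approximate solution with a random matrix bound comes from [DH1, CG, Ma]. Counting at fixed $k_x$, and cancelling its degeneracy with the factor $k_x$ of the nonlinearity, come from [Ma]. Vertex removal algorithms and the special role of ladders appear in [DH2, DH3]. Trading derivatives for radius of analyticity is the Cauchy–Kovalevskaya principle.

## 2. The perturbation expansion

In this section we construct the approximate solution and prove Theorem 1.1. We assume three propositions, which are proved in Section 3 and Appendix B.

### 2.1. The approximation series

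The profile $\phi_k=e^{-it\Lambda(k)}\psi_k$ solves
$$\dot\phi=\mathcal T_t(\phi,\phi),\qquad \mathcal T_t(f,g)_k=i\alpha k_xL^{-d/2}\sum_pe^{it\Omega_k(p)}f_pg_{k-p}.$$
Modes with $k_x=0$ remain zero. Define the complex damping
$$\gamma[f](k)=\frac{k_x}{\pi}\int(k_x-p_x)f(p)\frac{i}{\Omega_k(p)+i0}\,dp.$$
For even $f$ we have $\gamma[f](k)+\gamma[f](-k)=2\gamma_0[f](k)$. Keeping the damping of the kinetic solution fixed, let $n_\rho=\sum_j\rho^jn^{(j)}$ be the power series solution of
$$\partial_\tau n_\rho=-2\gamma_0[n]\,n_\rho+\rho\,\mathcal G(n_\rho,n_\rho),\qquad n_\rho(0)=n_{\rm in}.\tag{2.1}$$
By induction, $n^{(j)}\ge0$ and $n^{(j)}$ is supported in $|k|\le(j+1)D$.

**Proposition 2.1.** *There is $\delta\in(0,1/10)$ such that the series converges for $|\rho|\le(1+3\delta)^2$ and $\tau\le\tau_*$, and $n_1=n$. For each fixed $l$, the function $f=\partial_\tau^ln_\rho$ satisfies $|\gamma_0[f]|\le C$ and, for $|k-k'|\le1$,*
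$$|f(k)|\le C|k_x|e^{-c|k|},\qquad |f(k)-f(k')|\le Ce^{-c|k|}|k-k'|^\theta,$$
$$|\gamma[f](k)|\le C\langle k\rangle^C|k_x|^\theta,\qquad|\gamma[f](k)-\gamma[f](k')|\le C\langle k\rangle^C|k-k'|^\theta .$$

From now on kinetic quantities are evaluated at $\tau=t/T_{\rm kin}$. Let $\phi(z)=\sum_jz^j\phi^{(j)}$ be the formal solution of
$$\dot\phi=-T_{\rm kin}^{-1}\gamma[n]\phi+z\,\mathcal T_t(\phi,\phi)+z^2T_{\rm kin}^{-1}\gamma[n_{z^2}]\phi,\qquad\phi(0)=\psi(0).\tag{2.2}$$
At $z=1$ the two linear terms cancel. Each $\phi^{(j)}$ is a polynomial in the data, is supported in $|k|\le(j+1)D$, and satisfies $\phi^{(j)}_{-k}=\overline{\phi^{(j)}_k}$. The approximate solution is $\phi^{\le N}=\sum_{j\le N}\phi^{(j)}$.

### 2.2. Estimates of the approximate solution

For a function $F$ on $\{k_1+\dots+k_l=0\}$, put
$$\|F\|_{(l)}=\max\Big(T^{-(l-2)/2}\sup|F|,\ \ T^{(l-2)/2}\max_i\sup_{k_i}{\sum}^*|F|\Big),$$
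where the sum is over the other vectors.

**Proposition 2.2.** *Fix $m\ge2$ and $\varepsilon>0$. For all small $\kappa$, the following hold uniformly in the times and wave numbers.*

1. $\mathbb E|\phi^{(j)}_k(t)|^2\le T(1+\delta)^{-2j}$ *for $j\le N$.*
2. $\big|\mathbb E|\phi_k^{\le N}(t)|^2-n(t/T_{\rm kin},k)\big|\le T^{-c}$, *with $c$ independent of $m$ and $\varepsilon$.*
3. *$\phi^{\le N}$ has mean zero. For $2\le l\le m$, the joint cumulant of the $\phi^{\le N}_{k_i}(t_i)$ vanishes unless $\sum k_i=0$. In that case it equals*
$$L^{-d(l-2)/2}\sum_je^{i\lambda_j\cdot(t_1,\dots,t_l)}F_j(k_1,\dots,k_l)+O(e^{-N}),\qquad\sum_j\|F_j\|_{(l)}\le T^\varepsilon,$$
*where the $\lambda_j\in\mathbb R^l$ do not depend on the wave numbers.*

Let $P_H$ be the projection on $|k|\le H$. Let $X_{\sigma,H}$ be its range, restricted to $k_x\neq0$, with the norm
$$\|w\|_\sigma^2=\sum_k e^{2\sigma|k|}\,|w_k|^2/|k_x|.$$

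**Proposition 2.3.** *Fix $\varepsilon,M>0$, and let $\kappa$ be small. Let $1\le H\le T^M$, $0\le\sigma\le1/N$ and $\lambda\in\mathbb R$. Let $I'\subset I$ be an interval of length at most*
$$h=T^{-\varepsilon}\min\big(T,\sqrt{TL}/H\big).$$
*Except with probability $T^{-M}$, the operator $w\mapsto\int_{I'}e^{i\lambda t}P_H\mathcal T_t(\phi^{\le N},w)\,dt$ has norm at most $T^{-\varepsilon/4}$ on $X_{\sigma,H}$.*

### 2.3. Bound on the error of the approximation

**Theorem 2.4.** *Fix a small $\kappa$. With probability at least $1-L^{-A}$, we have*
$$\sup_{t,k}|\phi_k^{(j)}(t)|\le T^C(1+\delta)^{-j}\qquad(j\le N),\tag{2.3}$$
*(ZK) has a smooth solution on $I$, and $\sup_{t,k}|\phi_k-\phi_k^{\le N}|\le e^{-cN}$.*

*Proof.* We assume $T^{4\kappa}\le L/T$ and put $\varepsilon=\kappa/2$.

**Step 1.** (The residual.) Proposition 2.2(1) and Markov's inequality give (2.3) at $t=0$ and in $L^2_t$. Integrating (2.2) gives it for all $t$. The residual $\dot\phi^{\le N}-\mathcal T_t(\phi^{\le N},\phi^{\le N})$ equals
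$$-\sum_{\substack{i,j\le N\\ i+j\ge N}}\mathcal T_t(\phi^{(i)},\phi^{(j)})-T_{\rm kin}^{-1}\sum_{\substack{j\le N\\ j+2l+2>N}}\gamma[n^{(l)}]\phi^{(j)} .$$
By Cauchy's estimate, $|\gamma[n^{(l)}]|\le C\langle k\rangle^C(1+\delta)^{-2l}$. So the residual has norm at most $e^{-cN}$ for $\sigma\le1/N$.

**Step 2.** (The linearized equation.) Let $\sigma\le 1/N$, and let $H$ be at most a fixed power of $T$. Consider in $X_{\sigma,H}$ the equation
$$\dot w=2P_H\mathcal T_t(\phi^{\le N},w)+W(t)w+F,\qquad\|W\|\le e^{-\sqrt N}.$$
We claim that, outside an event whose probability is any prescribed power of $1/T$,
$$\sup_I\|w\|\le\exp\big(CT^\varepsilon(1+H\sqrt{T/L})\big)\big(\|w(0)\|+\sup_I\|F\|\big).\tag{2.4}$$

Take a much smaller exponent $\kappa'$, for which Proposition 2.3 holds with a large $M$, and let $N'=\lfloor T^{\kappa'}\rfloor$. Put $V(t)=2P_H\mathcal T_t(\phi^{\le N'},\cdot)$, and move the terms of order $j>N'$ into $W$. By (2.3), $\|V\|\le T^C$, and $W$ is still smaller than every power of $1/T$.

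Split $I$ into intervals $I'$ of length at most $h$. Let $\vartheta$ be the Fourier series of $1_{x>0}$ on $[-h,h]$, truncated at order $M_0$. Its coefficients have $\ell^1$ norm $O(\log M_0)$, and its $L^1$ error is $O(hM_0^{-1/2})$. Put
$$\mathcal Df(t)=\int_{I'}\vartheta(t-s)V(s)f(s)\,ds.$$
Give trigonometric polynomials $\sum_{|j|\le M_0}f_je^{i\pi jt/h}$ the norm $\sum\|f_j\|$. We take $M_0$ to be a large power of $T$. By Proposition 2.3 and a union bound over $I'$ and $\lambda=\pi j/h$, $|j|\le 2M_0$, the operator $\mathcal D$ has norm at most $1/4$ on this space.

It also maps $L^\infty(I')$ into this space with norm $T^C$, where $C$ does not depend on the power chosen for $M_0$. Hence $(1-\mathcal D)^{-1}$ has norm at most $T^C$ on $L^\infty$, and it enlarges constant functions by at most $4/3$.

Let $w_0$ be the value of $w$ at the start of $I'$. Then
$$w=w_0+\mathcal Dw+O\big((T^CM_0^{-1/2}+h\|W\|)\sup\|w\|+h\sup\|F\|\big).$$
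Therefore $\sup_{I'}\|w\|\le2\|w_0\|+T^C\sup\|F\|$. Iterating over the intervals proves (2.4).

**Step 3.** (Galerkin approximations.) For $0\le j\le j_*$, let
$$H_j=2^{j+2}D(N+1),\qquad \sigma_j=N^{-1}\big(1-j/(2j_*)\big).$$
Here $H_{j_*}\sim T^{C_*}$, and $C_*$ is fixed in Step 4. Let $\Phi_j$ solve $\dot\Phi_j=P_{H_j}\mathcal T_t(\Phi_j,\Phi_j)$ with the given data. It is global by conservation of $L^2$. Put $\Phi_{-1}=\phi^{\le N}$ and $\epsilon_j=\sup_I\|\Phi_j-\phi^{\le N}\|_{\sigma_j}$.

The difference $w=\Phi_j-\Phi_{j-1}$ solves the equation of Step 2 with
$$W=P_{H_j}\mathcal T_t\big(2(\Phi_{j-1}-\phi^{\le N})+w,\cdot\big).$$
For $j=0$ the forcing is minus the residual. For $j\ge1$ it is $(P_{H_j}-P_{H_{j-1}})\mathcal T_t(\Phi_{j-1},\Phi_{j-1})$. The square of $\phi^{\le N}$ has no frequencies in this shell, so
$$\|F\|_{\sigma_j}\le T^Ce^{-H_{j-1}/(2Nj_*)}\epsilon_{j-1}.$$
Since $T^\varepsilon\sqrt{T/L}\ll1/(Nj_*)$, this exponential cancels the part of (2.4) that depends on $H$. A continuity argument gives $\epsilon_0\le e^{-cN}$ and $\epsilon_j\le e^{CT^\varepsilon}\epsilon_{j-1}$. As $j_*=O(\log T)$ and $\varepsilon<\kappa$, all $\epsilon_j$ are at most $e^{-cN}$. This also justifies the required bound on $W$.

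**Step 4.** (Removing the cutoff.) Fix an integer $s>d/2+1$, and let $\psi_*$ be the function with profile $\Phi_{j_*}$. By Step 3, $\|\psi_*\|_{H^{s+1}}\le T^C$ with $C$ independent of $C_*$. Moreover $\psi_*$ solves (ZK) up to an error of $H^s$ norm at most $e^{-H_{j_*}/(4N)}$.

The classical energy method gives a unique smooth solution, which exists as long as its $H^s$ norm is bounded. For $v=\psi-\psi_*$ it gives
$$\tfrac d{dt}\|v\|_{H^s}\le T^C(1+\|v\|_{H^s})\|v\|_{H^s}+e^{-H_{j_*}/(4N)}.$$
If $C_*>C+3$, Gronwall's inequality gives $\|v\|_{H^s}\le e^{-T}$ on $I$. ∎

### 2.4. Proof of the main theorem

Let $\mathcal E$ be the event of Theorem 2.4. This gives (1).

Given $m$, choose a smaller order $N'=\lfloor T^{\kappa'}\rfloor$ for which Proposition 2.2 holds with $2m$ in place of $m$. On $\mathcal E$ we have $\phi=\phi^{\le N'}+O(e^{-cN'})$. The cumulants of $\phi^{\le N'}$ of order at least three are $O(L^{-1/2})$, and its covariance is $n+O(T^{-c})$. So its moments are bounded and have the form stated in (3).

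By Cauchy–Schwarz, inserting $1_{\mathcal E}$ changes these moments by $O(L^{-A/2})$. The phases $e^{it\Lambda(k_i)}$ cancel in each pairing. This proves (2) and (3). ∎

## 3. Lattice point counting and convergence results

Sections 3.1 and 3.2 set up the Dyson equation. Sections 3.3–3.6 estimate its terms, and Section 3.7 solves it and proves Proposition 2.2. Section 3.8 proves Proposition 2.3.

### 3.1. Feynman diagrams and skeletons

Take $m$ copies $\phi(z_1),\dots,\phi(z_m)$ with the same data, and put $\Gamma(t,k)=T_{\rm kin}^{-1}\int_0^t\gamma[n]$. Its real part is bounded. Duhamel's formula and Wick's theorem express the cumulants as sums over connected graphs with labelled legs, each divided by its number of automorphisms. Vertices carry times, and edges carry conserved momenta. Each half-edge has a copy index and a type, *in* or *out*. The rules are as follows.

- An edge of momentum $k$ carries a matrix $|k_x|g_b(t,s,k)$, called a *line*.
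- The in–in entries of the line, the *covariance*, are $e^{-\Gamma(t,k)-\Gamma(s,-k)}n_{\rm in}(k)$.
- Its in–out entries, the *response*, are $ik_x1_{t>s}e^{-\Gamma(t,k)+\Gamma(s,k)}$ for equal indices and zero otherwise. Its out–out entries vanish, and $g_b(t,s,k)=g_b(s,t,-k)^{\mathsf T}$.
- A cubic vertex has one out and two in half-edges, with a common index $i$. Its weight is $2\alpha z_iL^{-d/2}e^{it\Omega_v}$, where $\Omega_v$ is the sum of $\Lambda$ over the three incoming momenta.
- A counterterm vertex has one in and one out half-edge, with index $i$. Its weight is $z_i^2\gamma[n_{z_i^2}]/(ik_xT_{\rm kin})$.

We move a factor $|k_x|^{1/2}$ to each end of a line and call the remaining matrix $g$ the line. A graph vanishes if some set of vertices has only one boundary edge, because that edge has momentum zero. In particular all means vanish.

A *skeleton* is a connected cubic graph with $l\ge2$ legs in which every nonempty vertex set has at least three boundary edges, counting legs. The one exception allowed is the whole vertex set when $l=2$. The only skeleton with a double edge is the *melon*, which has two vertices and two legs.

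Let $S[g]$ be the counterterm plus the sum of the two-legged skeletons, with lines $g$ on the inner edges and no lines on the legs. Products of kernels mean composition in time at fixed $k$. As formal series in $z$, the sum $g$ of all two-legged graphs satisfies the Dyson equation [Wy, MSR]
$$g=g_b+g_b\,S[g]\,g .\tag{3.1}$$
The cumulant of order $l\ge3$ is the sum of the $l$-legged skeletons with the line $g$ on every edge, including the legs.

To see this, note that two vertex sets with two boundary edges each, if they meet or are adjacent, have a union with two boundary edges. So for $l\ge3$ the maximal such sets are disjoint, and absorbing them into lines leaves a unique skeleton. For $l=2$, first cut the graph at its bridges, and apply the same argument to the proper subsets of each piece.

Call a line *causal* if it has the symmetry of $g_b$, its out–out entries vanish, and its response is diagonal and zero for $t\le s$. For causal lines, the response edges of a nonzero graph form a forest rooted at the legs. Hence $S[g]$ has no in–in entry. Its out–in entry $\Sigma$ is retarded and involves only one copy. We call its out–out entry $\Pi$.

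### 3.2. The truncated Dyson equation

Let $|z_i|<1+2\delta$. We only need Taylor coefficients of total degree at most $mN$.

Replace $1_{t>s}$ by $\Theta(t-s)$, where $\Theta(x)=\min(1,x_+/\Delta)$ and $\Delta=e^{-N^2}$. There are at most $T^{CN}$ graphs of degree at most $mN$, each with integrand bounded by $T^{CN}$. So this changes the coefficients by $O(e^{-2N})$.

Put $e_j(t)=e^{i\pi jt/(2T_{\max})}$. For kernels on $I^2$ with values in a space $X$ of functions of $k$, define
$$\|F\|_{\mathcal A(X)}=\inf\Big\{\sum\|F_{jj'}\|_X:F=\sum F_{jj'}e_j(t)e_{j'}(s)\Big\},\qquad\|S\|_{\mathcal B(X)}=\sup_{j,j'}\Big\|\iint e_j(t)e_{j'}(s)S\Big\|_X .$$
Here $S$ may be a measure, and $X=\ell^\infty$ if it is omitted. Clearly $\|gSg'\|_{\mathcal A}\le\|g\|_{\mathcal A}\|S\|_{\mathcal B}\|g'\|_{\mathcal A}$. The Fourier coefficients of $\Theta$ are $O(\langle j\rangle^{-1})$, and their absolute sum is $O(N^2)$.

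Once the lines of a graph are expanded in exponentials, each vertex integral is at most $C\delta_T(\Omega_v+\lambda)$ for some $\lambda$. For $|\Omega|\le K^C$,
$$\delta_T(\Omega+\lambda)\le CT\sum_{|j|\le K^CT}\langle j+T\lambda\rangle^{-1}1_{|\Omega-j/T|\le1/T}.\tag{3.2}$$
The weights in this sum add up to $O(\log T)$.

Let $S^0$ have the single entry
$$\Pi^0_{ij}=\frac{z_iz_j\,\mathcal G(n_{z_iz_j},n_{z_iz_j})}{|k_x|T_{\rm kin}}\,\delta(t-s),$$
and define the *reference line* $g^0=\varphi(k/K)(g_b+g_bS^0g_b)$. By (2.1), its covariance for $t\ge s$ is
$$\varphi(k/K)\,e^{-\Gamma(t,k)+\Gamma(s,k)}\,n_{z_iz_j}(s,k)/|k_x|+O(K^C\Delta e^{-c|k|}).\tag{3.3}$$
Proposition 2.1 and the bounds on $\Theta$ give
$$\|g^0\|_{\mathcal A}+\big\||k_x|g^0\big\|_{\mathcal A(C^\theta)}\le K^C,\qquad\sum_j\|g^0_{jj'}\|_{\ell^\infty}\le K^C\langle j'\rangle^{-1}.\tag{3.4}$$
Also $|g^0|\le C$, its covariance is $O(e^{-c|k|})$, and the integral of $\|\partial_tg^0\|_{\ell^\infty}$ in either time is at most $K^C$.

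We seek a causal $g=g^0+g'$, with $g'$ supported in $|k|\le K/2$, such that
$$g=g^0+g^0(S[g]-S^0)g\qquad\text{for }|k|\le K/2.\tag{3.5}$$
From now on $S$ contains only skeletons with at most $mN$ vertices. Without the truncations, (3.5) is (3.1).

Since $S$ vanishes at $z=0$, these equations determine the Taylor coefficients recursively. In a graph of degree at most $mN$ that contributes to a cumulant, every momentum is at most $(mN+1)D<K/2$. So a holomorphic solution of (3.5) gives the correct coefficients of all cumulants up to that degree.

Call $k$ *high* if $|k_x|\ge r_0=T^{-c_0}$, and *low* otherwise. Call $g$ *admissible* if it is causal and
$$\|1_{\rm high}\,g'\|_{\mathcal A}\le T^{-c_1},\qquad\|1_{\rm low}\,g'\|_{\mathcal A}\le K^{C_1}.$$
The constant $c_0$ is fixed in Lemma 3.6, and $c_1,C_1$ are fixed in Section 3.7. In Sections 3.3–3.7 all momenta are $O(K)$.

### 3.3. Counting lattice points

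A *ladder* with $j$ rungs consists of distinct vertices $u_1,v_1,\dots,u_j,v_j$, with rungs $u_iv_i$ and rails $u_iu_{i+1}$, $v_iv_{i+1}$. A *pure ladder* is a two-legged skeleton made of a ladder with one more vertex at each end, which joins the two rails to a leg. The melon is the pure ladder with no rung.

Consider a skeleton with $V$ vertices, $l$ legs and $\chi=(V-l)/2+1$ loops. Fix the momenta of the legs, a distinguished leg $e_1$, and real numbers $\lambda_v$. Put
$$\mathcal Z={\sum}^*\prod_e|k_{e,x}|\prod_v1_{|\Omega_v-\lambda_v|\le1/T}.$$
The sum is over conserved momenta, and the first product is over the inner edges and $e_1$.

**Proposition 3.1.**

1. *We have $\mathcal Z\le K^{CV}T^{-\chi}$. If we also sum over the legs other than $e_1$, the bound is $K^{CV}T^{-\chi-l+2}$.*
2. *If all ladders have at most $J$ rungs, then $\mathcal Z\le K^{CV}T^{-\chi-\mathfrak r/28}$ for an integer $\mathfrak r\ge cV/J-Cl$. If $l=2$ and the skeleton is not a pure ladder, then $\mathfrak r\ge cV/J$.*

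*Proof.* The melon is covered by (A.1), so assume there is no double edge.

**Step 1.** (The algorithm.) End each leg other than $e_1$ at an extra vertex, which is never removed. An edge at a remaining vertex is *closed* if it is $e_1$ or leads to a removed vertex, and *open* otherwise. A vertex of the skeleton is *heavy* if it has three open edges, and *light* otherwise. Repeatedly apply the first available rule:

- (a) remove a vertex with at most one open edge;
- (b) remove two adjacent vertices with two open edges each;
- (c) remove a vertex with two open edges.

By connectedness all vertices of the skeleton are removed. A step is *free* if it removes a vertex on a cycle of the remaining graph. Each free step lowers the number of loops by one, so there are $\chi$ free steps. In the other steps, the open momenta are determined by the closed ones and the legs.

Each free step introduces one vector. The closed edge $e$ at a removed vertex supplies the weight $|k_{e,x}|$, so by (A.1) the step costs $K^C/T$. This holds even when all $x$-components are fixed. No weight is used twice, because an edge is closed at only one of its ends. This proves the first bound in (1). If the other legs are summed, the same order introduces $l-2$ more vectors, each at the same cost.

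**Step 2.** (There are many free steps of type (b).) Let $a,b,c$ count the three types of step. Let $X$ be the set of free (b) steps.

Count the components of the remaining graph that contain a cycle or an extra vertex. This number starts at $1$, ends at $l-1$, and increases at each non-free (b) or (c) step. It decreases only when the last cycle of a component without extra vertices is destroyed. That component is then itself a cycle, so the step belongs to $X$. Hence there are at most $|X|+l$ non-free (b) or (c) steps.

A *move* is a (b) or (c) step together with the (a) steps that follow it. The number of edges from the vertices removed in a move to the remaining graph starts at two and never increases. It decreases whenever a vertex that was heavy before the move is removed. So at most two heavy vertices lose an edge during a move.

Just before a (c) step no two light vertices are adjacent, and so no (a) step follows it directly. Suppose that $j\ge1$ steps of type (b) occur before the next (c) step. In this period at most $2(j+1)\le4j$ initially heavy vertices lose an edge. Each vertex removed by (a) is one of these or a neighbour of one. Therefore $a\le16b$.

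Since $V=a+2b+c$ and $\chi\le V/2$, we obtain
$$V\le72|X|+36l.\tag{3.6}$$

**Step 3.** (A rank estimate.) For a pair $u,v$ in $X$, let $f_{uv}$ be the sum of the $x$-components of the momenta entering through its two closed edges. Let $\mathfrak r$ be the rank of these linear forms on the flows that vanish on the legs.

Replace each such pair by two vertices $u^-,u^+$ joined by a *new edge*. Attach the two closed edges to $u^-$, and the two other outer edges to $u^+$. The new edge carries $f_{uv}$. Deleting the new edges cuts the graph into *blocks*. Contracting each block gives a connected multigraph $\mathcal H$, whose number of loops is $\mathfrak r$.

Call $e_1$ and the vertices $u^+$ *entrances*. Call the other legs and the vertices $u^-$ *exits*. The vertices that were not replaced are *ordinary*. Every block has an entrance, as one sees from the order of removal. By the skeleton property, a block without legs has degree at least two in $\mathcal H$.

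Consider a block with exactly one entrance and one exit. Its entrance is processed before its ordinary vertices. None of these is removed by a non-free (b) or (c) step. Indeed, such a step would split off a component inside the block that avoids the exit and contains a cycle. The last cycle of that component would be destroyed by a step in $X$, which is impossible for ordinary vertices.

So any (a) step in the block belongs to the move of the entrance pair. All ordinary vertices of the block are heavy when that move starts. Hence there is at most one (a) step, and it occurs only if the two edges at $u^+$ meet in one vertex. We call the third edge of that vertex a *neck*. A neck separates the entrance from the exit inside the block.

All other ordinary vertices are removed by (c). Give legs width one and the vertices $u^\pm$ width two. Counting half-edges in the block gives
$$\#\{\text{(c) steps}\}-\#\{\text{(a) steps}\}=\text{width of the exit}-\text{width of the entrance}.\tag{3.7}$$
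In particular, a block without legs and without a neck has no ordinary vertex. Its entrance and exit pairs are then consecutive rungs of a ladder.

The leaves of $\mathcal H$ contain legs. So $\mathcal H$ is a union of at most $3\mathfrak r+2l$ paths whose interior blocks have degree two and no legs. On such a path at most one interior block has two entrances, because none has two exits. At most one of the others has a neck, because two necks would bound a vertex set with two boundary edges. Each path therefore consists of at most three ladders, and $|X|\le3J(3\mathfrak r+2l)$. With (3.6), this gives $V\le CJ(\mathfrak r+l)$.

Suppose now that $l=2$ and $\mathfrak r=0$. Then $\mathcal H$ is a path from one leg to the other, and each block has one entrance and one exit. It is not a single block, by (3.7). No interior block has a neck, since the neck and $e_1$ would bound a vertex set. By (3.7), the end blocks have one ordinary vertex each and the others have none. So the skeleton is a pure ladder. This proves both lower bounds on $\mathfrak r$.

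**Step 4.** (The gain.) Let $r=T^{-1/14}$. Split $\mathcal Z$ according to the set $X_0\subset X$ of pairs with $|f_{uv}|\le r$.

Suppose $X_0$ has rank at least $\mathfrak r/2$. Complete independent forms from $X_0$ to a coordinate system by adding edge variables. The normalized number of possible $x$-components is then at most $K^{CV}r^{\mathfrak r/2}$. Apply Step 1 with these components fixed.

Otherwise $|X\setminus X_0|\ge\mathfrak r/2$. At each step of $X\setminus X_0$, use both resonance conditions and both closed weights. By Lemma A.2, the step costs $K^Cr/T$.

In both cases we gain $r^{\mathfrak r/2}=T^{-\mathfrak r/28}$. ∎

### 3.4. Ladders

Let two rails carry the momenta $k$ and $q-k$, and put $\mu(k)=|k_x(q_x-k_x)|^{1/2}$. We consider tensor-valued functions $F(t,t',k)$, with one time for each rail.

Attaching two rails is the operator
$$\mathsf GS(t,t',k)=\iint g(t,s,k)\,g(t',s',q-k)\,S(s,s',k)\,ds\,ds' .$$
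It maps $\mathcal B(\ell^p)$ to $\mathcal A(\ell^p)$ with norm at most $C\|g\|_{\mathcal A}^2$.

Attaching a rung is an operator $\mathsf R$ that is local in $(t,t')$. Up to contraction of indices and factors $z_i$, its kernel is
$$4\alpha^2\mu(k)\mu(k')\,|p_x|g(t,t',p)\,e^{it\Omega_1+it'\Omega_2},\qquad p=k-k'.$$
Here $\Omega_1=\Omega_k(k')$ and $\Omega_2=-\Omega_{q-k'}(q-k)$, so $\Omega_1+\Omega_2=\Omega_q(k')-\Omega_q(k)$. Introduce the positive kernel
$$P(k,k')=T\mu(k)\mu(k')|p_x|\,1_{|\Omega_1-\lambda_1|\le1/T}1_{|\Omega_2-\lambda_2|\le1/T}.$$
By (3.2), a bound for $P:\ell^a\to\ell^b$ that is uniform in $\lambda_1,\lambda_2$ gives the same bound for $\mathsf R:\mathcal A(\ell^a)\to\mathcal B(\ell^b)$, up to $K^C\|g\|_{\mathcal A}$.

**Lemma 3.2.**

1. *The row and column sums of $P$ are at most $K^C$, even without the factor $|p_x|$. With this factor, they are also at most $K^C\nu$, where $\nu(k)=\mu(k)/(|k|+1/T)$.*
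2. *There is $a>2$ with $\|P\|_{\ell^{a'}\to\ell^a}\le K^C$.*
3. *We have $\|P\|_{\ell^2\to\ell^2}\le K^C\langle Tq\rangle^{-c}$. The part of $P$ where the rung or one of the four rails is low has norm at most $K^Cr_0^c$ on $\ell^2$.*

*Proof.* We have $2\mu(k)\mu(k')\le|k_xk'_x|+|(q-k)_x(q-k')_x|$. In each of the two terms we keep only the resonance condition on the corresponding rail. Then (A.1) gives the first part of (1). The second part follows from (A.2) and the trivial bound.

Let $\zeta$ be a smooth bump supported in $1/2\le|\tau|\le2$, and let $b$ be as in Lemma A.3. For $1\le R\le CT$, let $P_R$ have the kernel
$$|k_xk_x'|\,b(p)\int\zeta(\tau/R)e^{i\tau(\Omega_1-\lambda)}\,d\tau .$$
Split $b=b_1+b_2$ as in Lemma A.3. At fixed $\tau$, the $b_1$ part is a convolution multiplied on both sides by bounded functions. So it contributes $(K/r)^CR^{-1/3}$ on $\ell^2$. By Schur's test and (A.1), the $b_2$ part contributes $K^Cr^\theta$. Choosing $r$ to be a small power of $1/R$ gives
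$$\|P_R\|_{\ell^2\to\ell^2}\le K^CR^{-c}.\tag{3.8}$$
Trivially $\|P_R\|_{\ell^1\to\ell^\infty}\le K^CR$.

Dominate $T1_{|x|\le1/T}$ by the Fourier transform of a smooth function of $\tau/T$ with compact support, and decompose dyadically in $\tau$. Interpolating the two bounds for $P_R$ and summing over $R$ proves (2).

By (2) and Hölder's inequality, restricting the input or output of $P$ to a set of measure $\epsilon$ gives $\ell^2$ norm at most $K^C\epsilon^c$. This handles low rails, and (1) handles a low rung.

Finally, $P$ connects each set $\{j\le T\Omega_q(k)<j+1\}$ to boundedly many others. By Lemma A.1(1), integrated in $k_x$, these sets have measure at most $K^C\langle Tq\rangle^{-1/2}$. This proves (3). ∎

Together with the bounds on $\ell^1$ and $\ell^\infty$, part (2) shows that $P$ maps $\ell^p$ to $\ell^{(a-1)p}$ for $p\ge2$. The dual statement also holds. On the lattice, $\|f\|_{\ell^\infty}\le L^{d/p}\|f\|_{\ell^p}$. Hence $J$ rungs map
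$$\ell^1\to\ell^2\quad\text{and}\quad\ell^2\to\ell^\infty\quad\text{with norm at most }K^{CJ}T^{\epsilon_J},\qquad\epsilon_J=Ce^{-cJ}.\tag{3.9}$$

These estimates lose $K^C$ for each rung. The next lemma removes that loss for arbitrarily long ladders.

**Lemma 3.3.** *For admissible $g$, all $q$ and all $j\ge0$,*
$$\|(\mathsf{GR})^j\|_{\mathcal A(\ell^2)\to\mathcal A(\ell^2)}\le K^C2^{-j},$$
*where $C$ does not depend on $C_1$. The same holds if an indicator function of $k$ is inserted in $\mathsf G$.*

*Proof.* If $|q|\ge r_0/2$, Lemma 3.2(3) gives $\|\mathsf{GR}\|\le T^{-c}$. So assume $|q|<r_0/2$. On high rails we then have $\mu(k)\sim|k_x|\sim|q_x-k_x|$.

We use an elementary perturbation fact. If $\|U^j\|\le M\vartheta^j$ for all $j$ and $\|U'-U\|\le\vartheta/M$, then $\|U'^j\|\le M(2\vartheta)^j$.

**Step 1.** (Short rungs.) Let $t_0=T^{1/10}$. Obtain $\mathsf N$ from $\mathsf{GR}$ by using reference lines, restricting the input and output to high rails, and multiplying the rung by $\varphi((t-t')/t_0)$. We claim that $\|\mathsf{GR}-\mathsf N\|\le T^{-c}$.

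Admissibility and Lemma 3.2 handle $g'$ and the low lines. For $|t-t'|\ge t_0$, split the Fourier coefficients of $|p_x|g^0$ as in Lemma A.3. The smooth part has $L^1_{t,t'}(\ell^2)$ bound $(K/r)^Ct_0^{-1/3}$. The other part has $\mathcal B(\ell^2)$ bound $K^Cr^\theta$, by Lemma 3.2(1). A suitable $r$ proves the claim.

**Step 2.** (Instantaneous rungs.) Let ${\rm Lip}\,F$ be the $\ell^2$-valued Lipschitz constant of $F$ in $t'$. Put
$$\|F\|_Y=\sup_{t,t'}\|F\|_{\ell^2}+T^{1/4}\,{\rm Lip}\,F .$$
Differentiating a rail gives ${\rm Lip}\,\mathsf NF\le K^Ct_0T^{-1}\sup\|F\|_{\ell^2}$. So $\mathsf N:\mathcal A(\ell^2)\to Y$ has norm at most $K^C$. In the other direction,
$$\|\mathsf NF\|_{\mathcal A(\ell^2)}\le K^C\Big(\sup_t\|F(t,t)\|_{\ell^2}+t_0^2\,{\rm Lip}\,F\Big).\tag{3.10}$$
Indeed, replacing $F(t,t')$ by $F(t,t)$ costs the second term. After this replacement, integrate in $t'$ at fixed $t$ and apply Schur's test with $\delta_T(\Omega_2+\lambda)$.

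Now replace $t'$ by $t$ in $F$, in the rails and in the smooth factors of the rung. This gives
$$\mathsf MF(u,u')=\alpha^2\int_Ig^0(u,t,k)\,g^0(u',t,q-k)\,\mathsf m(t)F(t,t)\,dt .$$
Let $g^0_\pm$ be the two one-sided values of the reference line at equal times, with $\Theta$ replaced by the Heaviside function. The kernel of $\mathsf m(t)$ is
$$4e^{it(\Omega_1+\Omega_2)}\mu(k)\mu(k')\sum_\pm|p_x|g^0_\pm(t,p)\int_{\pm\tau>0}\varphi(\tau/t_0)e^{-i\tau\Omega_2}\,d\tau .$$
Its $\ell^2$ norm is at most $K^C$, by Schur's test. The replacements, and the times within $2t_0$ of the ends of $I$, cost
$$\|\mathsf N-\mathsf M\|_{Y\to Y}\le K^Ct_0^2T^{-1/4}\le T^{-c}.$$
By the perturbation fact, applied twice, it suffices to prove $\|\mathsf M^j\|_{Y\to Y}\le K^C8^{-j}$.

**Step 3.** (Causality.) Expand $\mathsf M^j$ according to the types of the half-edges. Each rung now has a single time. Call the two rails between consecutive rungs a *gap*. If a gap contains a response line, orient it from the out end to the in end. The two rails cannot give opposite orientations, since $\Theta(x)\Theta(-x)=0$.

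The two vertices of a rung have two out half-edges, and at most one of these lies on the rung itself. So each interior rung has a gap oriented away from it. Consequently the gaps first point left, then at most one is unoriented, and the rest point right. The times form two increasing chains, and the time integral with its factor $\alpha^{2j}$ is at most $C^j/(j-2)!$ for $j\ge2$.

In the right chain, a rung followed by its gap has one of two forms:

- a covariance rung followed by two response rails;
- a response rung followed by one response rail and one covariance rail.

Conjugate by $\langle k\rangle^{d+3}$. In both cases the exponential decay of the covariance bounds the coefficient of the $\tau$ integral by $C\mu(k)\mu(k')\langle p\rangle^{-d-2}$. By Lemma A.1(2) and Schur's test, each dyadic piece in $\tau$ then has $\ell^2$ norm at most $C$, uniformly in $K$.

The region $|\tau|\le K^{-C}$ contributes $O(1)$ trivially. The region $|\tau|\ge K^C$ contributes $O(1)$ by (3.8). So each step has norm at most $C\log K$.

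The left chain is the transpose, with the inverse weight. The changes of weight, the turning point and the two ends cost $K^C$ once. Hence, for $j\ge2$,
$$\|\mathsf M^j\|_{Y\to Y}\le K^C\frac{(C\log K)^j}{(j-2)!}\le K^{C'}8^{-j}.\qquad∎$$

**Lemma 3.4.** *Let $J$ be large and $g$ admissible. Take a ladder with $j\ge J$ rungs, without its outer lines, and test the times of its four end vertices against any functions $e_i$. The resulting kernel is at most*
$$K^{CJ}T^{\epsilon_J}2^{-j}{\sum_{k''}}^*\mathsf D(k,k'')\mathsf D(k',k''),$$
*where the sum is over $|k''|\le CK$ and*
$$\mathsf D(k,k')=\alpha^2\mu(k)\mu(k')|p_x|\,\delta_T(\Omega_1)\delta_T(\Omega_1+\Omega_2).$$

*Proof.* The ladder is $\mathsf R(\mathsf{GR})^{j-1}$. By Lemma 3.2(1), its two end rungs give $K^C\nu(k)\nu(k')$ times the $\ell^1\to\ell^\infty$ norm of the rest. Use $\lfloor J/3\rfloor$ rungs on each side for (3.9), changing the constants in $\epsilon_J$. Use a fixed number of further rungs to gain $\langle Tq\rangle^{-2}$ from Lemma 3.2(3). Apply Lemma 3.3 to the others. This bounds the kernel by
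$$K^{CJ}T^{\epsilon_J}2^{-j}\langle Tq\rangle^{-2}\nu(k)\nu(k').$$
On the other hand, $|\Omega_1|\le K^C|k|$ and $|\Omega_1+\Omega_2|\le K^C|q|$. So
$$\mathsf D(k,k'')\ge K^{-C}\langle Tq\rangle^{-1}\nu(k)\mu(k'')|k_x-k_x''| .$$
Sum over a unit ball of $k''$ on which $\mu(k'')$, $|k_x-k''_x|$ and $|k'_x-k''_x|$ are all at least $1$. ∎

### 3.5. An upper bound for skeletons

**Proposition 3.5.** *Let $g$ be admissible.*

1. *The two-legged skeletons that are not pure ladders have a sum of $\mathcal B$ norm at most $T^{-c}$. Here $c$ is independent of $c_0,c_1,C_1$.*
2. *Fix $\varepsilon>0$, and let $\kappa$ be small. For $3\le l\le m$, the sum of the $l$-legged skeletons with at most $mN$ vertices has the form in Proposition 2.2(3), without the error term.*

*Proof.* Consider a maximal ladder with at least six rungs. A four-cycle that meets it is one of its own squares. Otherwise the four-cycle would extend the ladder, or close it into a graph without legs. Hence such maximal ladders are disjoint.

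Shorten each maximal ladder with at least $J+4$ rungs to six rungs, and mark it. The result is again a skeleton. Indeed, a cut with two edges misses one of the six rungs, and duplicating that rung would give such a cut in the original graph. All ladders of the result have at most $J+3$ rungs, and it is a pure ladder only if the original one was.

The original graph is determined by the marked graph and the lengths. There are at most $K^{CV}$ marked graphs with $V$ vertices.

In each long ladder, keep two rungs at each end and apply Lemma 3.4 to the rest. This replaces the middle by two rungs with kernel $\mathsf D$, and the factors $2^{-j}$ sum over the lengths. Expand all other lines in exponentials.

By (3.2), $\mathsf D$ is bounded by a combination of kernels $P$ with total weight $K^C$. So a marked graph contributes at most
$$K^{CJV}T^{\epsilon_JV}\,T^{V/2}\sup_{\lambda}\mathcal Z ,$$
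apart from the factor $L^{-d(l-2)/2}$. Note that $V/2-\chi=(l-2)/2$.

For (1), Proposition 3.1 bounds the total by $\sum_{V\ge1}(K^{CJ}T^{\epsilon_J-c/J})^V$. Fix $J$ with $\epsilon_J<c/(2J)$, and then take $\kappa$ small.

For (2), the same proposition bounds the sum of the norms $\|F_j\|_{(l)}$ by
$$\sum_VK^{CJV}T^{\epsilon_JV}\min\big(1,T^{Cm-cV/J}\big)\le K^{CJ^2}T^{CJ\epsilon_J}.$$
Since $J\epsilon_J\to0$, this is at most $T^\varepsilon$ for large $J$ and small $\kappa$. ∎

### 3.6. Asymptotics of the main terms

Let $E_0$ be the counterterm, plus the melon with reference lines, minus $S^0$. By Lemma 3.2(1) with $q=0$, we have $\|E_0\|_{\mathcal B}\le K^C$.

**Lemma 3.6.** *If $c_0$ is small, then $\|g^0E_0g^0\|_{\mathcal A}\le T^{-c}$ on the high momenta with $|k|\le K/2$.*

*Proof.* Let $\widehat E_0(j,j')=\iint e_j(t)e_{j'}(s)E_0$. By (3.4), it suffices to prove
$$|\widehat E_0(j,j')|\le K^C\langle j+j'\rangle^{-1},\qquad\text{and}\qquad|\widehat E_0(j,j')|\le T^{-c}\ \text{ for }|j|,|j'|\le T^{1/4}.$$
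We may use the Heaviside function and the main term of (3.3) in $E_0$, since the error is negligible in $\mathcal B$. The local terms satisfy the first bound.

The part of the melon with $t>s$ has the form
$$\alpha^2|k_x|{\sum_p}^*b(t,s,p)e^{i(t-s)\Omega_k(p)}.$$
Here $b$ is a smooth function of $(t,s)/T$ with values in $C^\theta$, with norms at most $K^C$. The part with $t<s$ is its transpose. Expand $b$ in a rapidly convergent Fourier series in time.

It remains to consider $|k_x|\sum^*_pb(p)\,\mathcal J(\Omega_k(p)+\lambda)$. Here $\lambda,\lambda'$ are the two time frequencies, $y=\lambda+\lambda'$, and
$$\mathcal J(x)=\alpha^2\int_0^{T_{\max}}e^{i\tau x}w(\tau)\,d\tau,\qquad w(\tau)=\int_0^{T_{\max}-\tau}e^{isy}\,ds .$$
Direct integration gives $|\mathcal J(x)|\le C\alpha^2\delta_T(y)\big(\delta_T(x)+\delta_T(x-y)\big)$. With (A.1), this proves the first bound.

For the second bound we may assume $|\lambda|,|\lambda'|\le CT^{-3/4}$. Since $|\mathcal J'|\le CT\delta_T$, replacing the sum by an integral costs $K^C(T/L+L^{-\theta})$. Put
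$$h(E)=|k_x|\int b\,\delta(\Omega_k-E)\,dp.$$
By Lemmas A.1 and B.1, $|h|\le K^C$, and $h$ is Hölder continuous on $|E|\le r_0^3/2$ with constant $(K/r_0)^C$.

The function $\mathcal J(x)-i\alpha^2w(0)/(x+i/T)$ is $O(\delta_T(x))$. Integration by parts shows that it is $O(T^{-1}x^{-2})$ for $|x|\ge T^{-1/2}$. Its integral is zero, because it is the Fourier transform of a continuous function that vanishes at $\tau=0$. Therefore
$$\int h(E)\,\mathcal J(E+\lambda)\,dE=\alpha^2w(0)\int h(E)\frac{i}{E+i0}\,dE+O\big((K/r_0)^CT^{-c}\big).$$
The main term is the Fourier coefficient of a kernel that is local in time, with $b$ evaluated at $t=s$. There the cutoffs $\varphi$ can be dropped, by the exponential decay of $n_\rho$.

For $\Sigma$, the local kernel is $i\,{\rm sgn}(k_x)\,4\pi\alpha^2z_i^2\gamma[n_{z_i^2}]\,\delta(t-s)$, which cancels the counterterm. For $\Pi$, the two time orders add up to $2\pi\delta(\Omega_k)$. With the symmetry factor $1/2$ of the melon, they give exactly $\Pi^0$. Finally choose $c_0$ so that the error is a negative power of $T$. ∎

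**Lemma 3.7.** *Let $g$ be admissible, and let $q$ be the momentum of the legs. All bounds below are in $\mathcal B$.*

1. *For high $q$, the pure ladders with at least one rung sum to $O(T^{-c})$, with $c$ independent of $c_1$.*
2. *For low $q$, the pure ladders sum to $O(K^C)$, with $C$ independent of $C_1$. Their contribution to $\Sigma$ is $O(T^{-c})$.*

*Proof.* An end vertex, tested against an exponential, is a source
$$U=2\alpha z_i|q_x|^{1/2}\mu(k)e^{is(\lambda-\Omega_q(k))}\delta(s-s').$$
By (A.2), $\|U\|^2_{\mathcal B(\ell^2)}\le K^C|q_x|/|q|$. By (A.1), the part of $U$ on low rails has squared norm at most $K^Cr_0$.

A pure ladder with $j$ rungs is the pairing of the other end vertex with $(\mathsf{GR})^j\mathsf GU$. So Lemma 3.2(3) proves (1). Also $\mathsf GU=F+O(T^{-c})$ in $\mathcal A(\ell^2)$, where $F$ uses only reference lines and high rails. Hence Lemma 3.3 proves the first part of (2).

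If $q$ is low and $|q|\ge r_0^{1/2}$, the factor $|q_x|/|q|$ is small, which gives the second part. So assume $|q|\le r_0^{1/2}$.

For $\Sigma$, only one copy occurs, and the leg at the source is of type in. Thus one of the two rails starts with an out half-edge. By causality, $F(t,t)$ has only an in–in entry. Add the two choices of that rail and use (3.3). Up to a negligible error, $F(t,t,k)$ equals
$$2i\alpha z_i|q_x|^{1/2}\int\Theta(t-s)\,\omega(t,s,k)\,\frac{k_xn_{z_i^2}(s,q-k)+(q_x-k_x)n_{z_i^2}(s,k)}{\mu(k)}\,e^{is(\lambda-\Omega_q(k))}\,ds,$$
where $\omega$ is the product of the damping factors and cutoffs.

Since $n_\rho$ is even, the numerator is $O(|q|^\theta)$. It is also $O(\mu^2)$. So the fraction is $O(|q|^{\theta/2})$, together with its derivatives in $s/T$. By (A.1), $F(t,t)$ is then, up to the same negligible error, a series in the $e_j(t)$ whose coefficients have $\ell^2$ norms summing to $T^{-c}$. This bounds the melon.

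Next, ${\rm Lip}\,F\le K^C\alpha$. If $|q|<r_0/2$, then (3.10) and Step 1 of Lemma 3.3 give $\|\mathsf{GR}F\|_{\mathcal A(\ell^2)}\le T^{-c}$. If $|q|\ge r_0/2$, the same follows from Lemma 3.2(3). Lemma 3.3 now sums the ladders. ∎

### 3.7. Solution of the Dyson equation

For admissible $g$, we solve the linear equation $\widetilde g=g^0+g^0(S[g]-S^0)\widetilde g$ on $|k|\le K/2$.

**Low momenta.** The counterterm is $O(K^Cr_0^\theta)$ by Proposition 2.1. So Proposition 3.5 and Lemma 3.7 give $\|\Sigma\|_{\mathcal B}\le T^{-c}$ and $\|\Pi-\Pi^0\|_{\mathcal B}\le K^C$, with $C$ independent of $C_1$.

By causality, $\Pi-\Pi^0$ occurs at most once in each term of the Neumann series. Hence the series converges. Choosing $C_1$ large, we obtain $\|\widetilde g-g^0\|_{\mathcal A}\le K^{C_1-1}$.

**High momenta.** Let $\mathsf G^0,\mathsf R^0$ be the ladder operators at $q=0$, with reference lines and with rails restricted to high $k$, $|k|\le K/2$. The derivative of the melon at $g^0$, in a direction supported on these momenta, is $\mathsf R^0$.

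Put $S'=S[g]-S^0-E_0$. Lemmas 3.2(1) and 3.7(1) and Proposition 3.5 give, for small $c_1$,
$$S'=\mathsf R^0g'_{\rm high}+O_{\mathcal B}(K^CT^{-2c_1}).$$
Here a melon that contains a low line gains a factor $r_0$.

Put $g^1=\sum_{j\ge0}g^0(E_0g^0)^j$. The $j$-th term contains $\lceil j/2\rceil$ disjoint factors $g^0E_0g^0$. So Lemma 3.6 gives $\|g^1-g^0\|_{\mathcal A}\le T^{-2c_1}$, if $c_1$ is small. Then $\widetilde g=\sum_{j\geq0}g^1(S'g^1)^j$, and
$$\|\widetilde g-g^0-\mathsf G^0\mathsf R^0g'_{\rm high}\|_{\mathcal A}\le K^CT^{-2c_1}.$$
By Lemma 3.3 and (3.9), the inverse of $1-\mathsf G^0\mathsf R^0$ has norm at most $K^{CJ}T^{\epsilon_J}$ on $\mathcal A(\ell^\infty)$. Fix $J$ with $\epsilon_J<c_1/2$.

**The fixed point.** Define $\Psi(g')=\widetilde g-g^0$ on low momenta, and
$$\Psi(g')=(1-\mathsf G^0\mathsf R^0)^{-1}\big(\widetilde g-g^0-\mathsf G^0\mathsf R^0g'_{\rm high}\big)$$
on high momenta. This map is holomorphic and preserves causality. In the norm
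$$\max\big(T^{c_1}\|g'_{\rm high}\|_{\mathcal A},\,K^{-C_1}\|g'_{\rm low}\|_{\mathcal A}\big)$$
it maps the unit ball into the ball of radius $1/4$. By Cauchy's estimate it is a contraction on the ball of radius $1/2$. Its fixed point is an admissible solution of (3.5), holomorphic for $|z_i|<1+2\delta$.

*Proof of Proposition 2.2.* By Section 3.2, up to $O(e^{-2N})$, the covariance of $\phi^{(j)}$ and $\phi^{(j')}$ is the coefficient of $z_1^jz_2^{j'}$ in the in–in entry of $|k_x|g$ between copies $1$ and $2$. Cauchy's estimate on $|z_i|=1+\delta$ gives (1).

It also shows that summing over $j,j'\le N$ gives the value at $z_1=z_2=1$, up to $e^{-cN}$. By (3.3) and admissibility, this value at equal times is
$$n+O(KT^{-c_1}+K^{C_1}r_0).$$
Using the construction with $m=2$, this proves (2).

Truncation at order $N$ in each variable is an integral over $|z_i|=1+\delta$ against the bounded kernel $\sum_{j\le N}z_i^{-j-1}$. So (3) follows from $\|g\|_{\mathcal A}\le K^C$ for $l=2$, and from Proposition 3.5(2) for $l\ge3$. ∎

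### 3.8. Norm estimate of random matrices

*Proof of Proposition 2.3.* Let $\mathcal M$ be the matrix of the operator in an orthonormal basis of Fourier modes. Its $(k,k')$ entry is
$$\alpha L^{-d/2}|k_xk_x'|^{1/2}\int_{I'}e^{it(\lambda+\Omega_k(k'))}\phi^{\le N}_{k-k'}(t)\,dt$$
times a bounded deterministic factor. It vanishes unless $|k-k'|\le K$.

Expand $\mathbb E\,{\rm tr}(\mathcal M^*\mathcal M)^j$ as a sum over cycles of $2j$ vertices. Then expand the expectation in cumulants, using Proposition 2.2(3) with $m=2j$ and loss $T^{1/j}$. The errors $O(e^{-N})$ are negligible. Each vertex now has the weight $\alpha|k_x|\delta_h(\Omega+\lambda')$, where $k$ is the preceding edge of the cycle and $\delta_h(x)=h\langle hx\rangle^{-1}$.

Fix the first edge $k_0$ and put $R=\langle k_0\rangle$. All edges of the cycle satisfy $K^{-C}R\le\langle k\rangle\le K^CR$. We have
$$|k_x|\delta_h\le K^CRh,\qquad|k_x|{\sum_{|p|\le K}}^*\delta_h\big(\Omega_k(p)+\lambda'\big)\le K^C\Xi,\qquad\Xi=\frac1R+\frac{Rh}L .\tag{3.11}$$
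For $|k|\le10K$, the second bound follows from (A.1). For larger $k$ we have $|\partial_{p_x}\Omega_k|\ge|k|^2/2$, and summing in $p_x$ gives $C(|k|^{-2}\log T+h/L)$ before the factor $|k_x|$.

Put $\mathcal W=\alpha^2Rh\,\Xi$. By the choice of $h$, $\mathcal W\le CT^{-\varepsilon}$. We estimate each term in two ways, omitting the factors $K^C$ and $\|F\|_{(l)}$.

First, use the supremum bound for each cumulant and sum the momenta in cyclic order. In a cumulant of order $l$, every momentum except the last is summed by (3.11). The cumulant therefore contributes
$$\alpha^l\,Rh\,\Xi^{l-1}T^{(l-2)/2}=\mathcal W\,\Xi^{l-2}.$$

Second, sum only the first momentum of each cumulant by (3.11). Use the $\ell^1$ bound of the cumulant for its other momenta. It then contributes
$$\alpha^l\,\Xi\,(Rh)^{l-1}T^{-(l-2)/2}=\mathcal W\,(\alpha^2Rh)^{l-2}.$$

The geometric mean of the two resulting bounds is $\mathcal W^j$. Summing over $k_0$ gives, for small $\kappa$,
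$$\mathbb E\,{\rm tr}(\mathcal M^*\mathcal M)^j\le(HL)^dT^{2-j\varepsilon}.$$
Choose $j$ large in terms of $M$ and $\varepsilon$, and apply Markov's inequality. ∎

## Appendix A. Counting and dispersive estimates

Up to sign, $\Omega$ is the sum of $\Lambda$ over three vectors with sum zero. So any of the three can serve as the fixed vector below.

**Lemma A.1.** *Let $R\ge1$, $\epsilon>0$ and $E\in\mathbb R$.*

1. *For each $p_x$,*
$$\big|\{|p_\perp|\le R:|\Omega_k(p)-E|\le\epsilon\}\big|\le\frac{CR^{d-2}\epsilon}{|k_x|+|k_x-p_x||k_\perp|}.$$
2. *We have*
$$\int\langle p\rangle^{-d-1}1_{|\Omega_k(p)-E|\le\epsilon}\,dp\le\frac{C\epsilon}{|k_x|\langle k\rangle}.$$

*If all vectors are $O(K)$ and $\epsilon\ge1/T$, the same bounds hold for normalized lattice sums.*

*Proof.* At fixed $p_x$,
$$\Omega_k(p)=k_x|p_\perp|^2+b\cdot p_\perp+{\rm const},\qquad b=-2(k_x-p_x)k_\perp .$$
If $|b|\ge4R|k_x|$, use monotonicity in the direction of $b$. Otherwise, restrict to two-dimensional planes, which is possible since $d\ge3$. In each plane the set is an annulus of area at most $2\pi\epsilon/|k_x|$. This proves (1).

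For (2), consider $|p|\le R$ with $R$ dyadic. Integrating (1) gives $CR^{d-1}\epsilon/|k_x|$, which suffices when $R\ge|k|/10$. When $R<|k|/10$, we have $|\partial_{p_x}\Omega_k|\ge|k|^2/2$, which gives $CR^{d-1}\epsilon/|k|^2$. Now sum over $R$.

For the lattice bounds, thicken each point to a cube of side $1/L$. This changes $\Omega_k$ by $O(K^2/L)$, which is less than $1/T$. ∎

For vectors of size $O(K)$ and $\epsilon\ge1/T$, part (1) gives
$$|k_x|\,L^{1-d}\#\{p_\perp:|\Omega_k(p)-E|\le\epsilon\}\le K^C\epsilon\qquad\text{for each }p_x,\tag{A.1}$$
$${\sum_p}^*|k_x-p_x|\,1_{|\Omega_k(p)-E|\le\epsilon}\le K^C\epsilon/|k| .\tag{A.2}$$

**Lemma A.2.** *Let $r=T^{-1/14}$ and $Q_p(k)=\Lambda(k+p)-\Lambda(k)$. If $p,p'=O(K)$ and $|p_x-p_x'|\ge r$, then for all $E,E'$,*
$$|p_xp_x'|{\sum_{|k|\le CK}}^*1_{|Q_p(k)-E|\le1/T}1_{|Q_{p'}(k)-E'|\le1/T}\le K^Cr/T .$$

In a (b) step, $k$ is the edge joining the pair, and $p$, $-p'$ are the momenta entering through the two closed edges.

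*Proof.* If $|p_x|\le r$ or $|p'_x|\le r$, apply (A.1) to the other condition. Otherwise put $w=p_\perp/p_x$ and $w'=p'_\perp/p_x'$. Then
$$Q_p/p_x-Q_{p'}/p'_x=2U(k_x)\cdot k_\perp+Bk_x+{\rm const},$$
where
$$U(x)=x(w-w')+p_\perp-p_\perp',\qquad B=(p_x-p_x')(3+|w|^2)+p'_x(|w|^2-|w'|^2).$$
The two conditions confine this expression to an interval of length $C/(rT)$.

Suppose $|w-w'|+|p_\perp-p'_\perp|\le r^3$. Then $|B|\ge r$ and $|U\cdot k_\perp|\le CK^2r^3$. So $k_x$ lies in an interval of length $CK^2r^2$, and (A.1) finishes the proof.

Otherwise $|U(k_x)|\ge r^4$, except on an interval of length $CKr$, where we again use (A.1). For the other $k_x$, the vector $k_\perp$ lies in a slab of width $C/(r^5T)$. On each line parallel to the slab, the first condition selects a set of length at most $C(rT)^{-1/2}$. The total measure is at most $K^Cr^{-11/2}T^{-3/2}\le K^Cr/T$. Thickening in $k_\perp$ transfers this bound to the lattice. ∎

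**Lemma A.3.** *Let $b$ be supported in $|p|\le CK$, vanish on $\{p_x=0\}$, and have $C^\theta$ norm at most $K^C$. For $0<r<1$, we can write $b=b_1+b_2$, linearly in $b$, so that $|b_2|\le K^Cr^\theta$ and*
$$\sup_y\Big|{\sum_p}^*b_1(p)e^{i\tau\Lambda(p)+iy\cdot p}\Big|\le(K/r)^C|\tau|^{-4/3}\qquad(1\le|\tau|\le CT).$$

*Proof.* Cut off the region $|p_x|\le r$ smoothly, and mollify at scale $r/10$. This defines $b_1$.

Apply Poisson summation. Since $K^C|\tau|\ll L$, all but boundedly many of the resulting integrals have non-stationary phase. Their sum is at most $(K/r)^CL^{-2}$.

In the remaining integrals, expand $b_1$ as a Fourier integral. This costs $(K/r)^C$ and leaves only a cutoff in $p_x$. The Fresnel integral in $p_\perp$ then has size $C|\tau p_x|^{-(d-1)/2}$. It leaves the phase
$$\tau p_x^3-\frac{|y_\perp|^2}{4\tau p_x}+y_xp_x,$$
whose third derivative is $6\tau+3|y_\perp|^2/(2\tau p_x^4)$. This has absolute value at least $6|\tau|$. Van der Corput's lemma gives a further factor $|\tau|^{-1/3}$, and $(d-1)/2\ge1$. ∎

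## Appendix B. The kinetic equation

We first compare nearby resonant surfaces. Put $\mathsf p=p-k/2$. Then
$$\Omega_k(p)=k\cdot\nabla\Lambda(\mathsf p)-\tfrac34\Lambda(k),$$
and the first term is a quadratic form in $\mathsf p$.

**Lemma B.1.** *Let $k_x,k'_x\ne0$, $|E|\le|k_x|^3/2$ and $|E'|\le|k'_x|^3/2$. Suppose $\epsilon=|k-k'|+|E-E'|\le1$, and put*
$$\varrho=\epsilon\big((\langle k\rangle+|\mathsf p|)/|k_x|\big)^3 .$$
*Radial projection in $\mathsf p$ identifies the part of $\{\Omega_k=E\}$ where $\varrho\le c$ with a part of $\{\Omega_{k'}=E'\}$. It moves $p$ and $k-p$ by $O(\varrho)$, and changes $k_x$ and the measure $\delta(\Omega-E)\,dp$ by factors $1+O(\varrho)$. On the unmatched part of either surface, the corresponding $\varrho$ is bounded below.*

*In particular, for $b\in C^\theta$ supported in $|p|\le CK$ and $|k|\le CK$, the function $\int b\,\delta(\Omega_k-E)\,dp$ is $\theta$-Hölder in $E$ on this range, with constant $(K/|k_x|)^C\|b\|_{C^\theta}$.*

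*Proof.* Let $e=E+\frac34\Lambda(k)$, so that $|e|\ge|k_x|^3/4$. In polar coordinates $\mathsf p=s\omega$, the surface is $s^2=e/(k\cdot\nabla\Lambda(\omega))$, with measure $s^d\,d\omega/(2|e|)$. On a common ray,
$$(s'/s)^2=\frac{e'}{k'\cdot\nabla\Lambda(\mathsf p)}=1+O\big(\epsilon(\langle k\rangle+|\mathsf p|)^2/|k_x|^3\big).$$
This formula, and the same one with the two surfaces exchanged, give the comparison. For the last statement, use $1\le C\varrho^\theta$ on the unmatched parts, together with Lemma A.1. ∎

*Proof of Proposition 2.1.*

**Step 1.** (Convergence.) Let $\|f\|=\sup\langle k\rangle^{d+2}|f|$, on even bounded Borel functions. By Lemma A.1(2),
$$|\gamma_0[f]|\le C\|f\|,\qquad|\mathcal G(f,g)|\le C|k_x|\langle k\rangle^{-d-3}\|f\|\|g\| .$$
So (WKE) and (2.1) are ordinary differential equations in a Banach space. By Duhamel's formula, they preserve nonnegativity when $\rho\ge0$.

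At $\rho=1$, the solution of (2.1) is $n$. By continuous dependence, (2.1) has a solution $\widetilde n\ge0$ on $[0,\tau_*]$ for some $\rho_1>1$. Induction gives $\sum_{j\le M}\rho_1^jn^{(j)}\le\widetilde n$ for every $M$. Hence $\|n^{(j)}\|\le C\rho_1^{-j}$.

Choose $\delta$ with $(1+3\delta)^2<\rho_1$. The series then converges, and $n_1=n$ by uniqueness. The supports of the $n^{(j)}$ give exponential decay in $k$. The equation gives the factor $|k_x|$, and the same bounds for time derivatives.

**Step 2.** (Regularity of $n_\rho$.) For $\epsilon_0>0$, let
$$[f]=\sup_{|k-k'|\le1}\langle k\rangle^{d+3}\frac{|f(k)-f(k')|}{(|k-k'|+\epsilon_0)^{1/3}} .$$
This is finite for $f=n_\rho$. Apply Lemma B.1 with $E=E'=0$. We have
$$\varrho^{1/3}\le C|k-k'|^{1/3}\langle k\rangle\min(\langle p\rangle,\langle k-p\rangle)/|k_x| .$$
In $\mathcal G(f,f)$, the factor that is not differenced decays exponentially. Hence Lemma A.1(2) gives $[\mathcal G(f,f)]\le C(1+[f])$. In the same way, for $0<|k_x|\le|k_x'|$,
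$$|\gamma_0[n](k)-\gamma_0[n](k')|\le C(|k-k'|+\epsilon_0)^{1/3}\frac{\langle k\rangle}{|k_x|}(1+[n]).$$
In (2.1) this difference is multiplied by $n_\rho(k)$, which absorbs the singular factor. The case $k_x=0$ follows from the pointwise bounds of Step 1.

Gronwall's inequality bounds $[n]$, and then $[n_\rho]$, uniformly in $\epsilon_0$. Let $\epsilon_0\to0$. Interpolation with the bounds of Step 1 gives the stated Hölder estimate for each time derivative.

**Step 3.** (The complex damping.) Put
$$h_k(E)=k_x\int(k_x-p_x)f(p)\delta(\Omega_k-E)\,dp,\qquad\text{so that}\qquad\gamma[f]=\frac1\pi\int h_k(E)\frac{i}{E+i0}\,dE.$$
Lemma A.1(1) gives $|h_k|\le C\langle k\rangle^C|k_x|/|k|$. For $|k|\le1$, symmetrize under $p\mapsto k-p$. Since $f$ is even,
$$(k_x-p_x)f(p)+p_xf(k-p)=O(|k|^\theta\langle p\rangle^{-d-1}),$$
and so $|h_k|\le C|k|^\theta$. Together these bounds give $|h_k|\le C\langle k\rangle^C|k_x|^{\theta/2}$.

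Also $\|h_k\|_{L^1}\le C\langle k\rangle^2$. By Lemma B.1, $h_k$ is Hölder continuous on $|E|\le|k_x|^3/2$, with constant $C(\langle k\rangle/|k_x|)^C$. The principal value therefore costs only a factor $\log(2\langle k\rangle/|k_x|)$. This gives the size bound for $\gamma[f]$, after decreasing $\theta$.

Replacing $i0$ by $i\epsilon$ changes $\gamma[f]$ by at most $C(\langle k\rangle/|k_x|)^C\epsilon^\theta$. The resulting function is Lipschitz in $k$ with constant $C\langle k\rangle^C\epsilon^{-2}$. Optimize in $\epsilon$, and use the size bound when $|k_x|$ is less than a small power of $|k-k'|$. This gives the Hölder bound, again with a smaller $\theta$. ∎
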